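# Feigenbaum-Coullet-Tresser universality and Thurston's contraction principle

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a short proof of Lyubich's theorem that the renormalization operator of real bounded type has a hyperbolic horseshoe, whose stable leaves are hybrid classes and whose unstable leaves cross the real hybrid classes transversally. Beyond classical background, the only input is the complex *a priori* bounds. Contraction and expansion follow from one estimate: the push-forward of a quadratic differential loses mass at every scale where the differential is singular, while the total loss is bounded. No rigidity theorem is used. The rigidity of real Feigenbaum parameters comes out as a by-product.

## Contents

1. Introduction
2. Bounds and pieces
3. Poincaré series and horizontal vectors
4. Cancellation at all scales
5. Hyperbolicity of the renormalization
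6. The horseshoe and its stable leaves
7. Unstable leaves

# 1. Introduction

1.1. *The Renormalization Conjecture.* Period doubling bifurcations in a family of unimodal maps accumulate at a geometric rate which does not depend on the family. Feigenbaum [F] and Tresser and Coullet [TC] found this law and proposed an explanation: a renormalization operator should have a hyperbolic fixed point with one expanding direction. Lyubich [L] proved this for all real bounded combinatorics. We give a shorter proof, in which the stable and the unstable directions are governed by the same inequality.

1.2. *Statement of the result.* Quadratic-like germs are taken up to affine conjugacy. For a germ $f$ with connected Julia set, $\mathcal H(f)$ is its hybrid class and $\chi(f)$ is its straightening, a point of the Mandelbrot set $M_0$. Fix a family $\mathcal L$ of $d$ disjoint real little Mandelbrot copies. The renormalization $R=R_{\mathcal L}$ acts on the strips $\chi^{-1}(M)$, $M\in\mathcal L$ (satellite roots removed), and continues analytically near them. The sequence of strips visited by an orbit is its *itinerary*. Let $\Sigma_d=\mathcal L^{\mathbb Z}$.

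Two orbits are *asymptotic* if their difference tends to zero on neighborhoods of definite size of the filled Julia sets. The *stable leaf* of $f$ is the component containing $f$ of the set of germs whose orbits are exponentially asymptotic to that of $f$. The *unstable leaf* of a two-sided orbit $(f_n)$ is swept out by the images of the local unstable manifolds at $f_{-n}$ under the branches of $R^n$ leading to $f_0$. As in [L, §8.5], it is considered near the connectedness locus.

HYPERBOLICITY THEOREM. *There is a compact $R$-invariant set $\mathcal A$ with the following properties.*

(i) *The itinerary is a homeomorphism from the space $\hat{\mathcal A}$ of two-sided orbits in $\mathcal A$ onto $\Sigma_d$. Thus $R|\mathcal A$ is conjugate to the shift whenever it is injective, which is always the case if the copies are maximal or $d=1$.*

(ii) *$R$ is uniformly hyperbolic on $\mathcal A$, with one-dimensional unstable direction.*

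(iii) *The stable leaf of $f\in\mathcal A$ is $\mathcal H(f)$. It is a complex analytic submanifold of codimension one.*

(iv) *Every unstable leaf is an analytic curve. It meets each hybrid class $\chi^{-1}(c)$, $c\in[-2,1/4)$, exactly once and transversally.*

*Remark.* In [L] the conjugacy on $\mathcal A$ itself is asserted for every $\mathcal L$. It is deduced from an injectivity lemma which concerns maximal copies. For some other families $R|\mathcal A$ is not injective (see §6.2), so the proviso in (i) is needed.

1.3. *Ingredients of the proof.* The push-forward $f_*$ does not increase the mass $\int|Q|$ of a quadratic differential. For an even map $f$, the mass lost at the pair $\pm z$ is
$$|Q(z)|+|Q(-z)|-|Q(z)+Q(-z)|.$$
The total loss is at most the mass of $Q-f_*Q$. So on most scales the loss is negligible, and there the rescaled $Q$ is almost even.

Suppose the poles of $Q$ lie in the postcritical set $\Lambda$. Since $\Lambda\cap(-\Lambda)=\{0\}$, an even differential has no poles away from the critical point. It follows that on most scales $Q$ almost annihilates the tangent vectors to the renormalized map.

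We apply this to the Poincaré series $Q=\sum f^k_*\Phi$. A polynomial $\Phi$ gives the transverse expansion. A $\Phi$ with three poles at a small scale gives the horizontal contraction. The same series shows that the horizontal space has codimension one.

1.4. *Structure of the paper.* Section 2 lists the results we quote and sets up the geometry. Section 3 describes the horizontal space. Section 4 contains the main estimate. Part (ii) is proved in Section 5, parts (i) and (iii) in Section 6, and part (iv) in Section 7.

1.5. *Historical notes.* Lanford [La] treated the doubling case with a computer. Sullivan [S] proved complex bounds and convergence of renormalization, and McMullen [McM2] obtained the exponential rate from the rigidity of towers. Lyubich [L] built the foliation by hybrid classes and derived the expansion from his Small Orbits Theorem and his rigidity theorem for complex maps. Levin [Le2] has recently found a soft proof of Sullivan's bounds.

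Both halves of the argument were later simplified. Avila and Lyubich [AL] derived the contraction from almost periodicity and the Schwarz Lemma. Smania [Sm1], [Sm2] gave infinitesimal proofs. The shortest route known to us combines [AL] with [Sm2]. It uses different mechanisms for the two directions, and it still needs Sullivan's rigidity theorem and the theory of external classes and of the hybrid foliation from [L, §§3–4]. None of this is needed below, and no lemma of [L] is quoted.

Several ideas are borrowed.

- The mass inequality is Thurston's contraction principle [DH2]. Epstein [E], Tsujii [Ts], Levin [Le1] and Makienko [Ma] used it, or the associated series, for transversality and rigidity. Definite cancellation in Poincaré series is the theme of [McM0].
- From Smania we take the plan of showing that vectors with bounded orbits are horizontal, and the compactness argument which makes the contraction uniform.
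- Horizontal vectors, the field $\alpha_0$ in §3.2, and the construction of backward orbits come from [L].
- The Banach space is that of [FMP], and Beltrami disks are used as in [AL].

We have not found the argument of Section 4 in the literature.

1.6. *Notation.* $\mathbb D_r$ is the disk $|z|<r$, $\mathbb D=\mathbb D_1$, and $P_c(z)=z^2+c$. For an open interval $J$, put $\mathbb C_J=(\mathbb C\setminus\mathbb R)\cup J$. The sign $\int$ denotes an area integral and $\oint$ an integral in $dz$. We write "qc" for quasiconformal. Vector fields and quadratic differentials are written as functions, with
$$f^*\alpha=\frac{\alpha\circ f}{f'},\qquad f_*Q(z)=\sum_{f(y)=z}\frac{Q(y)}{f'(y)^2},\qquad f_*|Q|(z)=\sum_{f(y)=z}\frac{|Q(y)|}{|f'(y)|^2}.$$

# 2. Bounds and pieces

2.1. *Background.* Our quadratic-like maps $f:U\to V$ have critical point $0$ and connected filled Julia set $K(f)$. The domains have smooth boundaries, and $f$ extends to a quadratic-like map whose domain contains $\bar V$. We quote four facts.

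**F1** (Straightening [DH1]). The map $\chi$ is continuous, and it is holomorphic on any analytic family of maps with connected Julia sets. Each $M\in\mathcal L$ has a homeomorphism $\sigma:M\to M_0$, taking $M\cap\mathbb R$ onto $[-2,1/4]$, with $\chi\circ R=\sigma\circ\chi$. Locally $R$ is a rescaled iterate $f^p$ on a fixed domain. The little Julia sets meet at most in their $\beta$-fixed points, which are then repelling [McM1, Ch. 7].

**F2** (Gluing [DH1, Ch. I]). Let $f:U\to V$ and $g:U'\to V'$ be hybrid equivalent. Any qc map $\phi:\mathbb C\setminus U\to\mathbb C\setminus U'$ conjugating them on $\partial U$ extends to a hybrid conjugacy with the same dilatation.

**F3** (Compactness [McM1, Thm. 5.8], [McM2, Lemma 7.1]). The germs having a representative with $\operatorname{mod}(V\setminus U)\ge\nu$ form a compact set. A germ is determined by its Taylor series at $0$.

**F4** (A priori bounds [S], [LS], [LY]). There are $\nu_0>0$ and $l$ such that $R^nP_c$ has a representative of modulus at least $\nu_0$ whenever $c$ is real, $n\ge l$, and $P_c$ is $n+1$ times renormalizable.

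For $g$ close to $f$, the map $\phi$ in F2 can be taken equal to the identity outside $V$ and smooth in $g$: put $\phi=g^{-1}\circ f$ near $\partial U$ and interpolate. So hybrid equivalent maps which are close to the same quadratic-like map are conjugate with dilatation close to $1$. By F3, those of modulus at least $\nu$ are conjugate with dilatation bounded in terms of $\nu$.

2.2. *The set $\mathcal A$.* We put the $\beta$-fixed point at $1$. A real even germ then has $K(f)\cap\mathbb R=[-1,1]$. Call it *Epstein* if the inverse $\iota$ of $f|(0,1)$ extends to a univalent map on $\mathbb C_{(f(0),1)}$ preserving the upper half-plane. Renormalizations of real quadratic polynomials are Epstein, and the property passes to limits.

Let $\mathcal E$ be the compact set of real even Epstein germs of modulus at least $\nu_0$ with $\chi(f)\in\bigcup_{M\in\mathcal L}M$. Let $\hat{\mathcal A}$ be the compact space of two-sided $R$-orbits $\mathbf f=(f_n)$ in $\mathcal E$, and let $\mathcal A$ be the set of their points.

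LEMMA 2.1. *For every past itinerary and every $c\in[-2,1/4)$ there is a backward orbit $(g_{-n})_{n\ge0}$ with this itinerary such that $\chi(g_0)=c$ and $g_{-n}\in\mathcal E$ for $n\geq1$. If $c$ is infinitely renormalizable, this orbit extends to an element of $\hat{\mathcal A}$.*

*Proof.* Let $c_n=\sigma^{-n}c$, with the prescribed branches. By F4, we can take a diagonal limit of the orbits $(R^{n+k}P_{c_n})_k$ as $n\to\infty$. $\square$

2.3. *Pieces.* For $f\in\mathcal A$ write
$$F_j=R^jf=f^{p_j}(b_jz)/b_j,$$
and let $\Lambda=\Lambda(f)$ be the closure of the orbit of $0$.

The little Julia sets of level $j\ge1$ meet $\mathbb R$ in $p_j$ subintervals of $(-1,1)$. They have disjoint interiors and are permuted cyclically. For $0\le k<p_j$, the map $f^k/b_j$ takes one of them diffeomorphically onto $[-1,1]$. Its inverse $\psi_{j,k}$ is composed of $z\mapsto b_jz$ and $k$ branches $\pm\iota$, so it is univalent on $\mathbb C_{(-1,1)}$. By the Schwarz Lemma, $\psi_{j,k}(\mathbb D)$ lies in the round disk having that interval as a diameter.

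We call the sets $\psi_{j,k}(\mathbb D)$ the *pieces* of level $j$ and denote their union by $Z_j$. They are pairwise disjoint, and the *central* one is $b_j\mathbb D$. The pieces of level $j+L$ are the $\psi_{j,k}$-images of the pieces of level $L$ of $F_j$. Moreover, $\Lambda=\bigcup_k\psi_{j,k}(\Lambda(F_j))$.

LEMMA 2.2. *There are $\rho<1$ and $\eta>0$ such that the following hold uniformly on $\mathcal A$.*

(a) *$\Lambda\subset Z_1\subset\mathbb D_\rho$, and the pieces of level $j$ have diameter $O(\rho^j)$.*

(b) *$\Lambda\cap(-\Lambda)=\{0\}$, and $\Lambda$ misses the annuli $\rho|b_j|\le|z|\le(1+\eta)|b_j|$.*

(c) *The $\psi_{j,k}$ extend to $S=\mathbb C_{(-1-\eta,1+\eta)}$. As $j\to\infty$, their values on any compact subset of $S$ approach $[-1,1]$.*

*Proof.* (a) The existence of $\rho$ follows from the compactness of $\mathcal A$. Each $\psi_{j,k}$ is a composition of $j$ maps $\mathbb D\to\mathbb D_\rho$, and these contract the hyperbolic metric by the factor $\rho$.

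(b) Points of $\Lambda$ in different pieces have different images. So if $\pm x\in\Lambda$, then $x$ and $-x$ share a piece at every level, and $x=0$.

By compactness, the sets $\psi_{1,k}([-\rho,\rho])$, $k\ge1$, stay a definite distance from $b_1[-1,1]$. Applying this to $F_{j-1}$, and taking $(1+\eta)\rho<1$, gives the second claim.

(c) By (b), the interval $b_j(-1-\eta,1+\eta)$ contains none of the points $f(0),\dots,f^{p_j-1}(0)$. So its successive pull-backs miss the critical value, and $\psi_{j,k}$ extends to a map $S\to\mathbb C_{(-1,1)}$. These maps form a normal family. By (a), their limits are constants in $[-1,1]$. $\square$

2.4. *A Banach space.* For $f\in\mathcal E$ choose a representative $f:U_f\to V_f$ so close to $K(f)$ that $f(\bar V_f)\subset S$. By compactness, the disks $V_f$ can be taken from a finite list, each serving a compact set of maps. Fix a symmetric Jordan neighborhood $\Omega$ of $[-1,1]$ compactly contained in all the $U_f$. Let $\mathcal B$ be the affine Banach space of bounded holomorphic functions $g$ on $\Omega$ with $g'(0)=0$ and $g(1)=1$. Its norm is $\|\cdot\|$.

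LEMMA 2.3. *Let $\Omega'$ be a neighborhood of $[-1,1]$. For all large $n$ and all $f\in\mathcal A$, the sets $f^k(b_nV_{F_n})$, $0\le k\le p_n$, are compactly contained in $\Omega'$. Hence $R^n$ extends analytically from functions close to $f$ on $\Omega'$ to bounded functions on $V_{F_n}$.*

*Proof.* For $1\le k\le p_n$ we have
$$f^k(b_nz)=\psi_{n,p_n-k}(F_n(z)) \tag{2.1}$$
on $[-1,1]$. By Lemma 2.2(c) and analytic continuation, (2.1) holds on $V_{F_n}$ and the values are close to $[-1,1]$. The rescaling factor $b_n$ is a repelling periodic point, so it moves analytically with the map. $\square$

Fix $N$ such that the lemma holds for $\Omega'=\Omega$ and $n\ge N$. Then $T=R^N$ is an analytic operator near $\mathcal A$ in $\mathcal B$, with compact derivative.

# 3. Poincaré series and horizontal vectors

In this section $f:U\to V$ is any quadratic-like map with connected $K=K(f)$.

3.1. *Horizontal vectors.* A tangent vector at $f$ is a holomorphic function $v$ near $K$, modulo the *trivial* vectors $a\circ f-f'a$ with $a$ affine. We always put $w=v/f'$. When $f(1)=1\ne f'(1)$, each vector has a unique *normalized* representative, with $v'(0)=v(1)=0$.

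A *qc vector field* is a continuous $\alpha=O(|z|)$ on $\mathbb C$ with bounded $\bar\partial\alpha$. Such fields are locally Hölder with every exponent less than $1$. Those with $\|\bar\partial\alpha\|_\infty\le1$ and $\alpha(0)=\alpha(1)=0$ form a compact family. The vector $v$ is *horizontal* if near $K$
$$v=\alpha\circ f-f'\alpha,\quad\text{that is,}\quad w=f^*\alpha-\alpha, \tag{3.1}$$
for a qc vector field $\alpha$ with $\bar\partial\alpha=0$ a.e. on $K$. Then $\bar\partial\alpha$ is $f$-invariant near $K$. If $f(1)=1$ and $\alpha(0)=\alpha(1)=0$, then $v$ is normalized.

The horizontal vectors form the tangent space to $\mathcal H(f)$. Indeed, $v$ is the velocity of the deformation of $f$ by the Beltrami coefficients $t\bar\partial\alpha$. Conversely, along a smooth curve in $\mathcal H(f)$, F2 gives hybrid conjugacies whose Beltrami coefficients are differentiable in the parameter. Differentiating the conjugacy equation gives (3.1).

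The derivative of $f\mapsto f^p$ in the direction $v$ is
$$(f^p)'\sum_{k<p}(f^k)^*w. \tag{3.2}$$
Up to a trivial vector, $DR\,v$ is the rescaling of (3.2). So if $v$ is horizontal, then $DR\,v$ is horizontal, and its field is a rescaling of $\alpha$. Rescaling does not change $\|\bar\partial\alpha\|_\infty$.

3.2. *The series.* Let $\Phi$ be integrable on $V$ and holomorphic off $K$. Put
$$\Theta\Phi=\sum_{k\ge0}f^k_*\Phi .$$
The annuli $f^{-k}(V\setminus U)$ are disjoint, so the series converges in $L^1$ on each of them. Its sum is holomorphic on $V\setminus K$ and satisfies $\Theta\Phi-f_*\Theta\Phi=\Phi$. It does not change when $V$ is replaced by $f^{-m}V$. For $Q$ holomorphic on $V\setminus K$ define
$$\langle Q,v\rangle=\frac1{2\pi i}\oint Qw,$$
where the contour goes closely around $K$.

Suppose $w=f^*\alpha-\alpha$ on $U\setminus K$, where $\alpha$ is continuous on $\bar V\setminus K$ with bounded $\bar\partial\alpha$. Suppose also that $\Phi$ is holomorphic near $\partial V$. For $Q=\Theta\Phi$, a change of variable and Stokes' theorem give
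$$2\pi i\langle Q,v\rangle=\oint_{\partial V}(Q-\Phi)\alpha-\oint_{\partial U}Q\alpha=2i\int_{V\setminus U}Q\,\bar\partial\alpha-\oint_{\partial V}\Phi\alpha .$$
Since $\bar\partial\alpha$ is invariant, the area integral unfolds:
$$2\pi i\langle \Theta\Phi,v\rangle=2i\int_{V\setminus K}\Phi\,\bar\partial\alpha-\oint_{\partial V}\Phi\alpha . \tag{3.3}$$

PROPOSITION 3.1.

(a) *If $v$ is horizontal and $\Phi$ is meromorphic with finitely many poles, all simple and in $K$, then*
$$\langle\Theta\Phi,v\rangle=-\sum_x\alpha(x)\operatorname{Res}_x\Phi .$$

(b) *If $\langle\Theta h,v\rangle=0$ for all polynomials $h$, then $v$ is horizontal. If moreover $v$ is bounded and holomorphic on $V$, then (3.1) holds on $U$ with $\|\bar\partial\alpha\|_\infty\le C\sup_V|v|$. The constant $C$ is locally uniform in $f$.*

(c) *The horizontal vectors form a hyperplane, the kernel of some $\langle\Theta h,\cdot\rangle$.*

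*Proof.* (a) Shrink $V$, and apply (3.3) and the Cauchy-Pompeiu formula.

(b) We may assume that $v$ is holomorphic on $V$. Take a smooth cutoff $\xi$, compactly supported in $V$ and equal to $1$ near $\bar U$. Put $\alpha_0=-\xi w$ outside $U$, and extend it smoothly to $\mathbb C\setminus K$ by the rule $\alpha_0=f^*\alpha_0-w$. Let $\mu=\bar\partial\alpha_0$ off $K$ and $\mu=0$ on $K$. Then $\mu$ is invariant, and $\|\mu\|_\infty=\sup|w\bar\partial\xi|$.

By (3.3), $\int h\mu=0$ for all polynomials $h$. So the Cauchy transform $\alpha$ of $\mu$, which solves $\bar\partial\alpha=\mu$, vanishes near $\infty$. The difference $\alpha-\alpha_0$ is holomorphic on the connected set $\mathbb C\setminus K$, hence it is zero. The function $\alpha\circ f-f'\alpha$ is holomorphic on $U$ because $\mu$ is invariant. It equals $v$ off $K$, hence everywhere.

(c) Let $\mathcal Q$ be the Banach space of integrable holomorphic functions on $V$, and let $\mathcal Q_0$ be the hyperplane $q(0)=0$. By (a) and (b), the horizontal space is the common kernel of the functionals $\langle\Theta h,\cdot\rangle$, $h\in\mathcal Q$.

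Such a functional is zero exactly when $\Theta h/f'$ extends holomorphically across $K$. This says that $\Theta h\in\mathcal Q_0$, or equivalently that $h\in(1-f_*)\mathcal Q_0$.

The operator $f_*:\mathcal Q_0\to\mathcal Q$ is compact, so $1-f_*$ has index $-1$. It is injective, since $\int_V|f_*q|\le\int_U|q|<\int_V|q|$ for $q\neq0$. So its image has codimension one, and the functionals span a line. $\square$

3.3. *Transverse nonsingularity.*

LEMMA 3.2. *If $f$ is renormalizable and $DR\,v$ is horizontal, then $v$ is horizontal.*

*Proof.* Otherwise, by Proposition 3.1(c), the whole image of $DR$ is horizontal. Let $K_k=f^k(K_0)$, $0\le k<p$, be the little Julia sets. Then some nonzero analytic functional $\ell$ carried by $K_0$ annihilates (3.2) for every $v$.

The $k$-th term of (3.2) contributes a functional $\ell_k$ of $v$ carried by $K_k$. The first one is $\ell_0(v)=\ell\big(((f^{p-1})'\circ f)\,v\big)$, where the factor does not vanish near $K_0$. The Cauchy transforms of the $\ell_k$ add up to zero on the connected complement of $\bigcup K_k$. So $\ell_0$, and with it $\ell$, is carried by $K_0\cap\bigcup_{k\ge1}K_k$.

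This set cannot be empty, so it is a repelling periodic point $x$. Let $m$ be its period, $\lambda$ its multiplier, and $\zeta$ a linearizing coordinate at $x$. By Runge's theorem, $\sum\ell_k$ vanishes on all germs along the cycle of $x$. Take $w=\zeta^i\,\partial/\partial\zeta$ at $x$, and $w=0$ at the other points of the cycle. The sum in (3.2) is then $w\sum_{s<p/m}\lambda^{s(i-1)}$, a nonzero multiple of $w$. These fields, for $i\geq0$, span a dense set of germs at $x$. Hence $\ell=0$, a contradiction. $\square$

# 4. Cancellation at all scales

Fix $f\in\mathcal A$, with $U=U_f$ and $V=V_f$. We only consider levels $j\ge j_0$, where $j_0\ge N$ is so large that $\bar Z_{j_0}\subset\Omega$.

4.1. *The mass inequality.* For $Q$ holomorphic on $V\setminus\Lambda$ put
$$\kappa_Q=\big(f_*|Q|-|f_*Q|\big)+|Q-f_*Q|,\qquad \delta(Q)=\int_V\kappa_Q+\int_{V\setminus U}|Q| .$$
Both terms of $\kappa_Q$ are nonnegative. If $Q$ is integrable, then $\int_Vf_*|Q|=\int_U|Q|$ and $\int_V|f_*Q|\ge\int_V|Q|-\int_V|Q-f_*Q|$. Hence
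$$\delta(Q)\le2\int_V|Q-f_*Q| . \tag{4.1}$$
Since $f_*|Q|\le|Q|+\kappa_Q$, mass is carried forward with a controlled error:
$$\int_X|Q|\le\int_{f^kX}|Q|+\sum_{i=1}^k\int_{f^iX}\kappa_Q . \tag{4.2}$$

Let $\mathbb A=\{\rho<|z|<1\}$. Define
$$Q^j(z)=b_j^2Q(b_jz),\qquad m_j(Q)=\int_{\mathbb A}|Q^j|,\qquad m(Q)=\sup_{j\ge j_0}m_j(Q).$$
Call $Q$ *admissible* if $m(Q)\le1$ and $\delta(Q)\le1$.

LEMMA 4.1. *The admissible differentials form a normal family on $V\setminus\Lambda$. If the $Q_i$ are admissible and $F_{j_i}\to F$, then a subsequence of $Q_i^{j_i}$ converges locally uniformly on $\mathbb D\setminus\Lambda(F)$.*

*Proof.* The annuli $\psi_{j,k}(\mathbb A)$ of a given level are disjoint, miss $\Lambda$, and surround all of $\Lambda$. By (4.2), each has mass at most $2$. The annulus $V\setminus U$ has mass at most $1$. Any compact subset of $V\setminus\Lambda$ lies in a region free of $\Lambda$ which is bounded by a curve in $V\setminus\bar U$ and by the core curves of the annuli of a deep level. The mean value inequality bounds $Q$ on these curves, and the maximum principle bounds it in the region.

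For the second claim, use a curve in $\mathbb A$ and the annuli of a fixed deep level $L$ of $F$. These annuli are the limits of the corresponding annuli of $F_{j_i}$. $\square$

4.2. *Scales without loss.*

LEMMA 4.2. *Let the $Q_i$ be admissible, and let $F_{j_i}\to F$ and $Q_i^{j_i}\to q$ as above. Assume that for every $L$*
$$\int_{Z_{j_i}\setminus Z_{j_i+L}}\kappa_{Q_i}\to0 .$$
*Then $q$ extends holomorphically to $\mathbb D$, and $q(0)=0$.*

*Proof.* Write $j=j_i$. Choose $s>0$ with $\bar{\mathbb D}_s\subset\Omega$ and $F(\bar{\mathbb D}_s)\subset\mathbb D\setminus\{0\}$. Let $X=-X$ be a compact subset of $\mathbb D_s\setminus\mathbb R$.

The preimage of $\Lambda(F)$ is real, so $F(X)$ misses $\Lambda(F)$. Hence for some $L$ and all large $i$, the set $F_j(X)$ misses the pieces of level $L$ of $F_j$. By (2.1), the sets $f^k(b_jX)$, $1\le k\le p_j$, are disjoint and lie in $Z_j\setminus Z_{j+L}$. So their total $\kappa_{Q_i}$-mass tends to zero. We draw two conclusions.

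First, the integral of $f_*|Q_i|-|f_*Q_i|$ over $f(b_jX)$ tends to zero. Since $f$ is even, this gives
$$|q(z)+q(-z)|=|q(z)|+|q(-z)|\quad\text{on }X .$$
Take $X$ with nonempty interior. Unless $q=0$, the meromorphic function $q(-z)/q(z)$ is real and nonnegative on an open set. So it is a constant $t\geq0$. Then $t^2=1$, and $q$ is even. Since $\Lambda(F)\cap(-\Lambda(F))=\{0\}$, it follows that $q$ is holomorphic on $\mathbb D\setminus\{0\}$.

Second, (4.2) with $k=p_j$ gives $\int_X|q|\le\int_{F(X)}|q|$. Let $X$ exhaust $\mathbb D_r\setminus\mathbb R$, where $r<s$. The set $F(\mathbb D_r)$ lies within $O(r^2)$ of the point $F(0)\ne0$, where $q$ is regular. Thus $\int_{\mathbb D_r}|q|=O(r^4)$, and so $q(z)=O(|z|^2)$. $\square$

PROPOSITION 4.3. *There is $C=C(f)$ such that $m(Q)\le C\delta(Q)$ for every integrable $Q$ holomorphic on $V\setminus\Lambda$.*

*Proof.* Otherwise there are $Q_i$ with $m(Q_i)=1$ and $\delta(Q_i)\to0$. Choose levels $j_i$ with $m_{j_i}(Q_i)\to1$.

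Suppose the $j_i$ are bounded along a subsequence. Any limit of the $Q_i$ vanishes on $V\setminus U$, hence on all of $V\setminus\Lambda$. Then $m_{j_i}(Q_i)\to0$ along this subsequence, a contradiction.

Suppose $j_i\to\infty$, and apply Lemma 4.2 at the levels $j_i-1$. We obtain $q$ holomorphic on $\mathbb D$ with $\int_{\mathbb A}|q|\le1$. By Lemma 2.2(b), also $\int_{b\mathbb A}|q|=1$, where $b=b_1(F)$ and $|b|\le\rho$. But the circular means of $|q|$ increase with the radius, so $\int_{b\mathbb A}|q|\le\rho^2\int_{\mathbb A}|q|<1$. $\square$

4.3. *The main estimate.* Let $v$ be bounded and holomorphic on $V$. Write $v_j$ for the normalized vector $DR^jv$.

PROPOSITION 4.4. *Assume that $\sup_{j\ge N}\|v_j\|<\infty$. For $n$ in an infinite set, let $\Phi_n$ be rational functions which are bounded in $L^1(V)$. Assume that their finite poles are simple and lie in $\Lambda\cap b_n\mathbb D$, and that $\sum a(x)\operatorname{Res}_x\Phi_n=0$ for every affine $a$. Then $\langle\Theta\Phi_n,v\rangle\to0$.*

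*Proof.* Let $Q_n=\Theta\Phi_n$. A partial sum $\tilde Q$ of this series is integrable and holomorphic off $\Lambda$, and $\tilde Q-f_*\tilde Q=\Phi_n-f^k_*\Phi_n$. By (4.1) and Proposition 4.3, after multiplying the $\Phi_n$ by a fixed small constant we may assume that all partial sums are admissible. By Lemma 4.1 and Vitali's theorem, the series converges on $V\setminus\Lambda$. By Fatou's lemma, $Q_n$ is admissible.

Let $\Gamma$ be a fixed loop around $[-\rho,\rho]$ in $\Omega\cap\mathbb D$. We claim that
$$\langle Q_n,v\rangle=\frac1{2\pi i}\oint_\Gamma Q_n^j\,\frac{v_j}{F_j'},\qquad j_0\le j\le n. \tag{4.3}$$
Let $\tilde w(b_jz)=b_jv_j(z)/F_j'(z)$. By (3.2), near the central part of $\Lambda$ we have
$$\sum_{k<p_j}(f^k)^*w=\tilde w+(f^{p_j})^*a-a$$
with $a$ affine. Define a holomorphic field $\alpha$ near $\Lambda$ as follows. In the central piece put $\alpha=a$. In the pieces $\psi_{j,k}(\mathbb D)$, successively for $k=1,\dots,p_j-1$, put $\alpha=f^*\alpha-w$. Then $w-(f^*\alpha-\alpha)$ equals $\tilde w$ near the central part of $\Lambda$ and vanishes near the rest.

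The contour defining $\langle Q_n,v\rangle$ can be shrunk onto $\Lambda$. Since $Q_nf^*\alpha$ is holomorphic at the points of $f^{-1}\Lambda\setminus\Lambda$, we get
$$\oint Q_n(f^*\alpha-\alpha)=\oint(f_*Q_n-Q_n)\alpha=-\oint\Phi_n\alpha=0 .$$
This proves (4.3).

Now let $L=\lfloor\sqrt n\rfloor$. The sets $Z_j\setminus Z_{j+L}$, $j=L,2L,\dots,L^2$, are disjoint. So one of them, say for $j=j(n)$, has $\kappa_{Q_n}$-mass at most $1/L$. By Lemmas 4.1 and 4.2, every subsequence has a further subsequence along which $Q_n^{j}/F_j'$ converges on $\Gamma$ to a function $q/F'$ holomorphic inside $\Gamma$. The $v_j$ are bounded, so (4.3) tends to zero by Cauchy's theorem. $\square$

# 5. Hyperbolicity of the renormalization

5.1. *A dichotomy.*

THEOREM 5.1. *Let $f\in\mathcal A$, and let $v$ be bounded and holomorphic on $V_f$. If $v$ is not horizontal, then $\|v_n\|$ is unbounded. If $v$ is horizontal, then $\|v_n\|\to0$, and $\|v_n\|\le C\sup_{V_f}|v|$ for $n\ge N$, with $C$ independent of $f$.*

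*Proof.* Suppose $\|v_n\|$ is bounded. Proposition 4.4 with $\Phi_n=h$ gives $\langle\Theta h,v\rangle=0$ for every polynomial $h$. By Proposition 3.1(b), $v$ is horizontal.

Now let $v$ be horizontal, with $\alpha$ as in Proposition 3.1(b). Let $\alpha_n$ be $\alpha(b_nz)/b_n$ minus an affine field, chosen so that $\alpha_n(0)=\alpha_n(1)=0$. By Lemma 2.3,
$$v_n=\alpha_n\circ F_n-F_n'\alpha_n\quad\text{on }\Omega .$$
This gives the uniform bound. Pass to a subsequence along which $F_n\to F$ and $\alpha_n\to\alpha_\infty$. Then $v_n\to v_\infty=\alpha_\infty\circ F-F'\alpha_\infty$, and we must show that $v_\infty=0$.

Fix three distinct times $k_1,k_2,k_3$. Put $x_i=F_n^{k_i}(0)$ and
$$\Phi_n(z)=\frac{b_n}{(z-b_nx_1)(z-b_nx_2)(z-b_nx_3)} .$$
The norm of $\Phi_n$ in $L^1(\mathbb C)$ does not depend on $b_n$, and it is bounded because the $x_i$ have distinct limits. The sum $\sum\alpha\operatorname{Res}\Phi_n$ is the second divided difference of $\alpha_n$ at $x_1,x_2,x_3$. By Propositions 3.1(a) and 4.4, it tends to zero.

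So $\alpha_\infty$ agrees with an affine field on the critical orbit of $F$. Hence $v_\infty$ agrees with a trivial vector on this orbit, which accumulates at $0$. Thus $v_\infty$ is trivial. Being normalized, it is zero. $\square$

5.2. *Uniform estimates.* Let $E^s(f)$ be the set of vectors $v$ tangent to $\mathcal B$ for which $DT\,v$ is horizontal. By Proposition 3.1(c) and Lemma 3.2, it is a closed hyperplane. On vectors defined near $K(f)$ it coincides with the horizontal space.

THEOREM 5.2. *The hyperplanes $E^s(f)$ depend continuously on $f\in\mathcal A$. There is a continuous invariant field of complementary lines $E^u(\mathbf f)$, $\mathbf f\in\hat{\mathcal A}$. The operators $DT^n$ contract $E^s$ and expand $E^u$ at a uniform exponential rate.*

*Proof.* By Theorem 5.1, for some constant $C$,
$$v\in E^s(f)\iff\|DT^nv\|\le C\|v\|\ \text{ for all }n .$$
So the bundle $E^s$ is closed, and $DT^{-1}E^s(Tf)=E^s(f)$.

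*Contraction.* The image under $DT$ of the unit ball bundle of $E^s$ has compact closure in $E^s$. Each vector of this closure has an iterate of norm less than $1/(2C)$, and this is an open condition. All later iterates have norm less than $1/2$. By compactness, $\|DT^n|E^s\|\le1/2$ for some $n$.

*Continuity.* Let $f_i\to f$ and $e\notin E^s(f)$. Write $E^s(f_i)=\ker\ell_{f_i}$ with $\ell_{f_i}(e)=1$. Since $E^s$ is closed, the $\ell_{f_i}$ are bounded and converge pointwise to $\ell_f$. Now $\ell_f$ is a nonzero multiple of $\ell_{Tf}\circ DT$, and $DT$ is compact. So the convergence holds in norm.

*Expansion.* Let $a_n(f)>0$ be the norm of the map induced by $DT^n$ on the one-dimensional quotients by $E^s$. It is a continuous multiplicative cocycle. Suppose $a_n(f)$ is bounded for some $f$. Then the component of any orbit $DT^nv$ along $E^s$ is contracted at each step up to a bounded error, so the orbit is bounded. This contradicts Theorem 5.1. So each $f$ has some $n$ with $a_n(f)>2$. By compactness, $a_n\ge c\lambda^n$ with $c>0$ and $\lambda>1$.

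*The unstable line.* Choose unit vectors $e_n$ at $f_{-nN}$ at distance at least $1/2$ from $E^s$. Scale the vectors $DT^ne_n$ so that $\ell_{f_0}$ equals $1$ on them. Consecutive terms then differ by the image under $DT^n$ of a bounded vector of $E^s$, divided by $a_n(f_{-nN})$. So they converge exponentially and uniformly in $\mathbf f$. The limit spans $E^u(\mathbf f)$. $\square$

The splitting is also invariant under $DR$. For $E^s$ this is Lemma 3.2, and $E^u$ consists of the vectors with bounded backward orbits. By Lemma 2.3, the estimates hold on any neighborhood of the Julia set after a bounded delay. This proves (ii).

5.3. *Local manifolds.* We use the standard invariant manifold theorem for noninvertible maps of Banach spaces [R, §15]. In adapted norms, it gives $\varepsilon>0$ and $\theta<1$ with these properties.

**H1.** The maps whose $T$-orbits stay $\varepsilon$-close to that of $f$ form a holomorphic graph $\mathcal W^s_{\rm loc}(f)$ over a ball in $E^s(f)$. Their orbits approach that of $f$ at the rate $O(\theta^n)$.

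**H2.** The maps with a backward $T$-orbit $\varepsilon$-close to that of $\mathbf f$ form a holomorphic disk $\mathcal W^u_{\rm loc}(\mathbf f)$. Along these backward orbits, distances and tangent vectors shrink at the rate $O(\theta^n)$.

**H3.** Two $T$-orbits in $\mathcal A$ which are $\varepsilon$-close at times $-n,\dots,n$ are $O(\theta^n)$-close at time $0$.

# 6. The horseshoe and its stable leaves

6.1. *Contraction along hybrid classes.*

LEMMA 6.1. *Let $f\in\mathcal A$, and let $g:U\to V$ be hybrid equivalent to $f$, with $\operatorname{mod}(V\setminus U)\ge\nu$. For $n\ge n_0(\nu)$, the germ $R^ng$ is given on $V_{F_n}$ by a rescaled iterate of $g|U$. The difference $R^ng-F_n$ tends to zero there exponentially, uniformly in $f$ and $g$.*

*Proof.* By F2 there is a hybrid conjugacy from $f|U_f$ to a restriction of $g$ whose Beltrami coefficient satisfies $\|\mu\|_\infty\le k^2$, with $k=k(\nu)<1$. For $t\in\mathbb D$, let $H_t$ be the qc map with coefficient $t\mu/k$ which fixes $0$ and $1$. The maps $g_t=H_t\circ f\circ H_t^{-1}$ depend holomorphically on $t$, and $g_k=g$. By Lemma 2.3, for $n\ge N$ we have
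$$R^ng_t=H_{t,n}\circ F_n\circ H_{t,n}^{-1}\quad\text{on }H_{t,n}(V_{F_n}),\qquad H_{t,n}(z)=H_t(b_nz)/H_t(b_n).$$

The $H_{t,n}$ fix $0$ and $1$, and they have the same dilatation as $H_t$. So for small $t$, all the $R^ng_t$ are $\varepsilon$-close to $F_n$. By H1, $R^ng_t-F_n\to0$ for these $t$. On a fixed small disk around $z=0$, this difference is bounded and holomorphic in $t\in\mathbb D$. By the three circles theorem, it tends to zero there for $t=k$ as well, uniformly in $f$ and $g$.

Consider any limit $(G,F,H)$ of $(R^ng,F_n,H_{k,n})$ as $n\to\infty$, with $f$ and $g$ allowed to vary. The maps $G$ and $F$ agree near $0$, so by F3 they define the same germ. The domain $H(U_F)$ of $G$ contains a neighborhood of $K(G)=K(F)$ whose size depends only on $\nu$.

Hence $R^ng-F_n\to0$ on a neighborhood $\Omega'$ of $[-1,1]$ depending only on $\nu$. Lemma 2.3 extends the convergence to $V_{F_n}$, and H1 makes it exponential. $\square$

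6.2. *The horseshoe.* For $\tau\in\Sigma_d$, let $I(\tau)$ be the set of real parameters whose forward itinerary is that of $\tau$. By F1 it is a nested intersection of compact intervals. So it is an interval or a point.

THEOREM 6.2. *Each $I(\tau)$ is a point, and the itinerary is a homeomorphism $\hat{\mathcal A}\to\Sigma_d$.*

*Proof.* Consider the continuous map
$$\hat{\mathcal A}\to\{(\tau,c):c\in I(\tau)\},\qquad\mathbf f\mapsto(\text{itinerary},\ \chi(f_0)).$$
It is onto by Lemma 2.1. If $\mathbf f$ and $\mathbf g$ have the same image, then $f_{-n}$ and $g_{-n}$ are hybrid equivalent for all $n$, and Lemma 6.1 gives $\mathbf f=\mathbf g$. So the map is a homeomorphism. By uniform continuity of its inverse, there is $r>0$ such that $f_0$ and $g_0$ are $\varepsilon$-close whenever the itineraries agree and $|\chi(f_0)-\chi(g_0)|\le r$.

Fix $\tau$. The orbits with this itinerary are parametrized by $c\in I(\tau)$. Each $\chi(f_k)=\sigma^kc$ is a monotone function of $c$ with values in $[-2,1/4]$. So $I(\tau)$ can be cut into $O(n)$ intervals on each of which all the $\chi(f_k)$, $|k|\le nN$, vary by at most $r$. By H3, $f_0$ varies by $O(\theta^n)$ on each of these intervals. Its total oscillation on $I(\tau)$ is therefore $O(n\theta^n)$ for every $n$. Thus $f_0$ is constant, and $I(\tau)$ is a point. $\square$

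Every copy is obtained by tuning maximal copies, so it corresponds to a word in them. The renormalization operator defined by the maximal copies is injective on real maps [MvS, p. 440]. Hence $R|\mathcal A$ is injective unless one word of $\mathcal L$ is a final segment of another. This completes the proof of (i).

*Remark.* Let $\mathrm A$ and $\mathrm B$ be two maximal real copies. The copies with words $\mathrm A$, $\mathrm{BA}$, $\mathrm{BB}$ are disjoint. The two pasts $\dots,\mathrm{BB},\mathrm{BB},\mathrm{BA}$ and $\dots,\mathrm{BB},\mathrm{BB},\mathrm A$ spell the same sequence of maximal copies. Give them the same future. By Theorem 6.2 for $\{\mathrm A,\mathrm B\}$, the two orbits have the same $f_0$, but their $f_{-1}$ lie in different strips. So $R|\mathcal A$ is not injective for this family.

6.3. *Stable leaves.* For $f\in\mathcal A$, Theorem 6.2 shows that $\chi(f)$ is the limit of the tips $\sigma^{-n}(-2)$ of the nested copies containing it. So $\chi(f)\in\partial M_0$. By F1 and the open mapping theorem we obtain:

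(∗) *A connected analytic family of quadratic-like maps with connected Julia sets which meets $\mathcal H(f)$ is contained in $\mathcal H(f)$.*

For $g\in\mathcal W^s_{\rm loc}(f)$, the map $Tg$ is quadratic-like. All further renormalizations are obtained by iterating it inside $\Omega$, so its critical point does not escape. By (∗),
$$T(\mathcal W^s_{\rm loc}(f))\subset\mathcal H(Tf). \tag{6.1}$$

*Proof of* (iii). The class $\mathcal H(f)$ is connected by the disks $g_t$, and it lies in the stable set of $f$ by Lemma 6.1. Conversely, let the orbit of $g$ be asymptotic to that of $f$. By H1 and (6.1), some renormalization of $g$ is hybrid equivalent to some $F_n$. This leaves only countably many values for $\chi(g)$. Since $\chi$ is continuous, the component of $f$ in the stable set is $\mathcal H(f)$.

Now take $g:U\to V$ in $\mathcal H(f)$. Work in the Banach space of normalized bounded holomorphic functions on a small neighborhood of $\bar U$. By Lemma 6.1, for large $n$ the operator $R^n$ maps a neighborhood of $g$ analytically into $\mathcal B$. Near $g$, the class $\mathcal H(f)$ lies in
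$$Y=(R^n)^{-1}\mathcal W^s_{\rm loc}(F_n).$$

If $DR^nv$ is tangent to $\mathcal W^s_{\rm loc}(F_n)$, then $DR^{n+N}v$ is horizontal by (6.1), and $v$ is horizontal by Lemma 3.2. There are vectors which are not horizontal, so $R^n$ is transverse to $\mathcal W^s_{\rm loc}(F_n)$. Thus $Y$ is a complex hypersurface near $g$. Its maps have nonescaping critical points, so $Y\subset\mathcal H(f)$ near $g$ by (∗). $\square$

# 7. Unstable leaves

Fix $\mathbf f\in\hat{\mathcal A}$. Let $\mathcal M^u$ be the set of germs $g_0$ with connected Julia set which have a backward orbit $(g_{-n})$ asymptotic to $(f_{-n})$, with the same itinerary.

For large $n\in N\mathbb Z$, the map $g_{-n}$ lies in the local unstable manifold at $f_{-n}$, and $g_{-n}-f_{-n}\to0$ on $V_{f_{-n}}$. Near $g_0$, the unstable leaf is the image under $R^n$ of a small disk around $g_{-n}$ in that manifold.

LEMMA 7.1. *The straightening is injective on $\mathcal M^u$. At each point of $\mathcal M^u$ the leaf is a nonsingular holomorphic curve, transverse to the hybrid class.*

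*Proof.* Fix a large $m\in N\mathbb Z$, and let $n\to\infty$ in $N\mathbb Z$.

Suppose $g_0,\tilde g_0\in\mathcal M^u$ are hybrid equivalent. Then so are $g_{-n}$ and $\tilde g_{-n}$. By F2, they are conjugate by qc maps whose dilatation tends to $1$. Rescaling these maps, we obtain conjugacies between $g_{-m}$ and $\tilde g_{-m}$ on the filled Julia sets. They fix $0$ and $1$, so they converge to the identity. Hence $g_{-m}=\tilde g_{-m}$, and $g_0=\tilde g_0$.

Let $u_{-m}\ne0$ be tangent to the local unstable manifold at $g_{-m}$, and let $u_{-n}$ be its preimages. By H2 and Lemma 2.3, $u_{-n}\to0$ on $V_{f_{-n}}$. Suppose that $u_0=DR^mu_{-m}$ is horizontal (this includes the case $u_0=0$). By Lemma 3.2, all the $u_{-n}$ are horizontal. By Proposition 3.1(b), their fields can be chosen with $\|\bar\partial\alpha_n\|_\infty\to0$. Rescale these fields to level $-m$ and make them vanish at $0$ and $1$. They then tend to zero and satisfy
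$$u_{-m}=\alpha_n\circ g_{-m}-g_{-m}'\alpha_n\quad\text{on }K(g_{-m}).$$
So $u_{-m}=0$, a contradiction. Thus $u_0$ is not horizontal. By Proposition 3.1(c), its span is complementary to the tangent space of $\mathcal H(g_0)$. $\square$

*Proof of* (iv). For $c\in[-2,1/4)$, Lemma 2.1 gives a backward orbit $(g_{-n})$ with the past itinerary of $\mathbf f$ and with $\chi(g_0)=c$. We have $g_{-n}-f_{-n}\to0$, uniformly in $c$. Otherwise a limit of the shifted pairs of orbits would give two different elements of $\hat{\mathcal A}$ with the same itinerary, contrary to Theorem 6.2.

So $\gamma(c)=g_0$ belongs to $\mathcal M^u$. By Lemma 7.1, it is the only point of the leaf in $\chi^{-1}(c)$, and the intersection is transverse. Uniqueness and the compactness of $\mathcal E$ show that $\gamma$ is continuous. Thus $\gamma$ is an arc through $f_0$. It is the image, under a single iterate $R^n$, of a real arc in a local unstable manifold, and so it is real analytic. $\square$

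*Remark.* For maximal copies, arcs with different past itineraries are disjoint by [MvS, p. 440]. They depend continuously on the past, which ranges over a totally disconnected compact space. So $\gamma$ is also the connected component of $f_0$ in the part of its unstable set lying over $[-2,1/4)$.
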